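\documentclass{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\sF}{\mathsf F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Spec}{Spec}

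\begin{document}
\frontmatter

\title[The Hasse principle over function fields of curves]
{The Hasse principle for simply connected groups\\
over function fields of curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve over a number field $k$, and let $G$ be a simply
connected semisimple $k$-group with no factor of type $E_8$. We prove that
a $G$-torsor over $k(C)$ is trivial if it is trivial over $k_v(C)$ for
every place $v$ of $k$. Apart from type $E_8$, this settles a conjecture of
Colliot-Th\'el\`ene for groups defined over the field of constants. It is
the two-dimensional counterpart of the theorem of Kneser and Harder. In
type $E_8$ we reduce the conjecture to the split group over totally
imaginary fields.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

\section{}
Let $k$ be a number field. Borovoi and Kaletha \cite{BK} express the Galois
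cohomology set $H^1(k,G)$ of a reductive $k$-group through $\pi_1(G)$ and
the cohomology at the real places. The one nonabelian ingredient of their
formula is the Hasse principle for simply connected groups. That principle
is due to Kneser and Harder outside type $E_8$, and to Chernousov in type
$E_8$; see \cite[Chapter 6]{PR}. Any comparable theory over global fields
of dimension two requires a Hasse principle of the same kind, and this is
the subject of the present paper.

\section{}
Let $C$ be a smooth projective geometrically integral curve over $k$. Put
$K=k(C)$, and $K_v=k_v(C)$ for each place $v$ of $k$. Colliot-Th\'el\`ene
conjectured (see \cite{PP}) that for a simply connected semisimple
$K$-group $G$ the map
\begin{equation}\label{e:loc}
H^1(K,G)\longrightarrow\prod_v H^1(K_v,G)
\end{equation}
has trivial kernel.

By Kato's Hasse principle for $H^3$ \cite{Kato}, the conjecture holds
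whenever the Rost invariant of $G$ has trivial kernel over $K$. This covers
$\SL_1(A)$ for $A$ of square-free index \cite{MS}, and quasi-split groups
without factors of type $E_8$ \cite{Ga,Ch}. For groups defined over $k$,
Gille proved the conjecture when $K=k(t)$; see \cite{PP}. For an arbitrary
curve, the closest earlier result is that of Parimala and Preeti \cite{PP}.
They treat the $k$-groups of types $B_n$, $C_n$, $G_2$, $F_4$, those of
non-trialitarian type $D_n$, and those of type ${}^2\!A_n$ whose algebra
has square-free index. For the parallel problem over function fields of
$p$-adic curves, see \cite{CTPS,PPS,PS}.

\section{}
Our main result is the following.

\begin{theorem}[\S\ref{ss:end}]\label{t:main}
Let $G$ be a simply connected semisimple group over a number field $k$,
with no factor of type $E_8$. Then for every curve $C$ as above, the map
\eqref{e:loc} has trivial kernel.
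\end{theorem}

\begin{remark}
Real places are allowed, and nothing is assumed about the reduction of $C$
or about the Tits algebras of $G$. The cases not covered by the results
quoted above are the groups of inner and outer type $A$ whose index is not
square-free, and the non-quasi-split groups of types ${}^{3,6}D_4$, $E_6$,
and $E_7$. For types $B_n$, $C_n$, and non-trialitarian $D_n$ we rely on
\cite{PP}.
\end{remark}

\begin{remark}
Theorem \ref{t:main} falls short of the full conjecture in two ways. We do
not treat $K$-groups that are not defined over $k$, and we do not settle
type $E_8$.
\end{remark}

The main tool for exceptional groups is a descent theorem whose proof is
uniform in the type and includes $E_8$.

\begin{theorem}[\S\ref{ss:quadratic}]\label{t:descent}
Let $G$ be an absolutely simple simply connected $k$-group, not of type
$A$, which is quasi-split over a quadratic extension $L/k$. If a class in
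the kernel of \eqref{e:loc} becomes trivial over $L(C)$, then it is trivial.
\end{theorem}

A $k$-group of type $E_8$ splits over every totally imaginary extension of
$k$. Hence Theorems \ref{t:main} and \ref{t:descent} give:

\begin{corollary}
If the conjecture holds for the split group of type $E_8$ over all totally
imaginary number fields, then it holds for all simply connected semisimple
groups defined over number fields.
\end{corollary}

\section{}
The idea of the proof is as follows. Let $X$ be a torsor that is trivial
over $L(C)$. A reduction of $X$ to a Borel subgroup over $L(C)$, intersected
with its conjugate, reduces $X$ to a torus $T$. One would like to remove the
components of the resulting $T$-torsor one at a time, inside subgroups of
type $A_1$. Each such step is obstructed by a class in $H^3$, and the Rost
invariant of $X$ controls only the sum of these classes.

We make all the obstructions vanish by choosing the Borel reduction in
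general position on an arithmetic surface with generic fiber $C$. At a
closed point of good reduction, an obstruction can appear only if the two
conjugate Borel subgroups have a relative position of codimension at least
$3$, and a surface can avoid such positions. At the finitely many remaining
places we approximate a local trivialization. This is done uniformly on the
compact set of those points of the analytic curve whose residue field does
not contain $L$. That set plays the role that $C(\R)$ plays at a real place.
The same kind of approximation leads to a theorem on reduced norms, which
is the basis of our treatment of type $A$.

Several of the algebraic devices are borrowed. Intersecting conjugate
parabolic subgroups goes back to Harder, and the use of subgroups of type
$A_1$ in groups split by a quadratic extension goes back to Weisfeiler and
Chernousov; see \cite{PR,Ch}. Splitting an algebra one symbol at a time is
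the method of \cite{MS,Su} in cohomological dimension $2$. Our induction on
the index for hermitian forms is modeled on that of Bayer-Fluckiger and
Parimala \cite{BP}.

\section{}
Chapter \ref{c:prelim} collects known results and sets up the approximation
arguments. Chapter \ref{c:norms} is about reduced norms and settles inner
type $A$. Chapter \ref{c:unitary} settles outer type $A$. Chapter
\ref{c:exc} deals with exceptional groups and completes the proofs.

\section*{Notation and terminology}
\begin{itemize}
\item All fields have characteristic $0$. We write $C_v=C\times_k k_v$, and
$Kk_1=k_1(C)$ for a finite extension $k_1/k$. The residue field of a point
$x$ is $\kappa(x)$.
\item A torsor over $K$ is \emph{locally trivial} if it is trivial over
every $K_v$. This property is preserved by finite extensions of $k$.
\item We write $H^3(\sF)=H^3(\sF,\Q/\Z(2))$. By \cite{MS}, its $n$-torsion
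subgroup is $H^3(\sF,\mu_n^{\otimes2})$.
\item $C_v^{\rm an}$ is the Berkovich curve \cite{Be}, and $\mathcal H(\xi)$
is the completed residue field of $\xi\in C_v^{\rm an}$. For archimedean
$v$, its points are just the closed points of $C_v$.
\item Let $V$ be a $k$-vector space. To \emph{approximate} an element of
$V\otimes k_v$ means to approximate it inside $V_0\otimes k_v$ for some
finite-dimensional subspace $V_0\subset V$.
\end{itemize}

\chapter{Torsors and approximation on curves}\label{c:prelim}

\section{Known results}

\begin{fact}[{Kato \cite[Theorem 0.8, Proposition 5.2]{Kato}}]\label{f:Kato}
\leavevmode
\begin{enumerate}
\item[\rm(1)] The map $H^3(K)\to\bigoplus_vH^3(K_v)$ is injective. An element
$(\rho_v)$ lies in its image if the residues of the $\rho_v$ at the closed
points of the curves $C_v$ are the localizations of one element of
$\bigoplus_{x\in C}\Br\kappa(x)$.
\item[\rm(2)] Let $v$ be finite. A class in $H^3(K_v)$ is zero if its residues
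vanish at all points of codimension $1$ of a regular proper model of $C_v$.
\end{enumerate}
\end{fact}

\begin{fact}\label{f:Rost}
Let $G$ be absolutely simple and simply connected over a field $\sF$, and
let $r_G\colon H^1(\sF,G)\to H^3(\sF)$ be its Rost invariant \cite{GMS}.
\begin{enumerate}
\item[\rm(1)] Twisting by a cocycle $f$ replaces $r_G$ by $r_G-r_G(f)$
\cite[Lemme 7]{Gi}.
\item[\rm(2)] Suppose that $G$ is simply laced, and that $H\subset G$ is
absolutely simple and is geometrically the derived group of a Levi subgroup.
Then $r_G$ restricts to $r_H$ \cite{GMS}.
\item[\rm(3)] The kernel of $r_G$ is trivial if $G=\SL_1(A)$ with $A$ of
square-free index \cite{MS}, or if $G$ is quasi-split of type $G_2$, $F_4$,
${}^{3,6}D_4$, $E_6$, or $E_7$ \cite{KMRT,Ga,Ch}.
\item[\rm(4)] Let $G=\SU(h_0)$ for a hermitian form $h_0$ over a quadratic
extension of $\sF$. Then $r_G$ sends a form $h$ to the Arason invariant of
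the trace form of $h\perp-h_0$ \cite[31.44]{KMRT}. In particular its kernel
is trivial if $I^4\sF=0$, for instance if $\sF=K_v$ with $v$ finite.
\end{enumerate}
\end{fact}

\begin{fact}\label{f:local}
\leavevmode
\begin{enumerate}
\item[\rm(1)] Let $v$ be archimedean. A class in $H^3(K_v)$, or a torsor under
a connected linear $K_v$-group, is trivial if it is trivial over all real
closures of $K_v$ \cite{Sch}.
\item[\rm(2)] A Brauer class on a smooth projective curve over a local field
is zero if it vanishes at all closed points (Witt, Lichtenbaum \cite{Li}).
\item[\rm(3)] A quadratic form in $I^3K$ with zero Arason invariant and zero
signatures is hyperbolic. Indeed, $I^4K(\sqrt{-1})=0$, so $I^4K$ is
torsion-free \cite{EKM}.
\item[\rm(4)] Varieties of parabolic subgroups over number fields satisfy the
Hasse principle (Harder; see \cite[\S7]{Bo}).
\end{enumerate}
\end{fact}

In (1) it suffices to test the fields $\R((\pi))$ obtained by completing
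$K_v$ at the real points of $C_v$, since every ordering extends to one of them.

\section{Torsors over curves}

\begin{lemma}\label{l:curves}
Let $G$ be absolutely simple and simply connected.
\begin{enumerate}
\item[\rm(1)] If $G$ is defined over $k$, then a locally trivial $G$-torsor
$X$ over $K$ extends to a $G$-torsor over $C$.
\item[\rm(2)] If $G$ is defined and isotropic over a field $k_0$, then a
generically trivial $G$-torsor over a smooth affine $k_0$-curve is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \cite[Lemma 4.1]{CTPS} we may work over the completion
$\kappa((\pi))$ of $K$ at a closed point. By Steinberg's theorem, $X$ is given
by a cocycle over the maximal unramified extension. This cocycle twists the
Galois action on the Bruhat--Tits building \cite{BT}. Let $o$ be the standard
hyperspecial vertex. The twisted action preserves the type of $o$, and we
must find a fixed vertex of this type.

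Let $\mathfrak f$ be a stable facet. We are done if it has a vertex of the
type of $o$. Otherwise, the facets obtained from $\mathfrak f$ by adding one
such vertex are the geometric points of a variety $\mathcal P$ of parabolic
subgroups over $\kappa$. For a place $u$ of $\kappa$, the torsor $X$ is trivial
over $\kappa_u((\pi))$. Over that field the maximal stable facets are
conjugate, so each has a vertex of the type of $o$. Thus
$\mathcal P(\kappa_u)\ne\emptyset$. By Fact \ref{f:local}(4) we have
$\mathcal P(\kappa)\neq\emptyset$, which gives the required vertex.

(2) This is strong approximation; compare \cite{Ha}. The torsor is trivial
over each completed local ring $\widehat O_x$ \cite{Ni}. It is therefore
given by finitely many elements of the sets
$G(\widehat K_x)/G(\widehat O_x)$, where $\widehat K_x$ is the fraction field.
The Cartan decomposition gives
$G(\widehat K_x)=G(\widehat K_x)^+G(\widehat O_x)$. Here $G(\widehat K_x)^+$ is
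generated by the unipotent radicals of two opposite proper parabolic
$k_0$-subgroups. These radicals are affine spaces, and we conclude by the
Chinese remainder theorem.
\end{proof}

\section{Test fields}\label{ss:test}

Fix a monic separable polynomial $\Phi\in k[t]$ and a nonempty affine open
$C^\circ\subset C$ such that $\Phi$ has a root in $\kappa(y)$ for every
$y\in C\smallsetminus C^\circ$. Put
\[
\Lambda_v=k_v[C^\circ],\qquad
\Omega_v=\{\xi\in C_v^{\rm an}\mid \Phi\text{ has no root in }\mathcal H(\xi)\}.
\]
By Hensel's lemma (or directly, if $v$ is archimedean) there is $c_v>0$ such that
\begin{equation}\label{e:Hensel}
|\Phi(b)|\ge c_v\quad\text{for all $b$ in any complete extension of $k_v$
containing no root of $\Phi$.}
\end{equation}
Hence $\Omega_v$ is closed, and therefore compact. It does not meet
$C\smallsetminus C^\circ$. We write $\|\cdot\|_v$ for the supremum norm on
$\Omega_v$.

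Suppose $\Omega_v\ne\emptyset$, and let $B_v$ be obtained from $\Lambda_v$ by
inverting all $\Phi(a)$ with $a\in\Lambda_v$. By \eqref{e:Hensel}, the elements
of $B_v$ are bounded on $\Omega_v$. Every closed point of $C_v^\circ$ outside
$\Omega_v$ is a zero of some $\Phi(a)$. So $B_v$ consists of the functions in
$K_v$ with no pole in $\Omega_v$.

We shall use a finite set of places $\Sigma$, always taken sufficiently large.
It contains the archimedean places and a finite place $v_0$ at which $\Phi$
has a root, so that $\Omega_{v_0}=\emptyset$. Let $O$ be the ring of
$\Sigma$-integers. We assume that $C$ has a smooth projective model $\cC$ over
$O$, that $\Phi\in O[t]$ has invertible discriminant, and that $C^\circ$ extends
to an affine open $\cC^\circ=\Spec\Lambda$ outside which $\Phi$ has a root in
every residue field. By strong approximation, any family
$(\varphi_v\in\Lambda_v)_{v\in\Sigma\smallsetminus\{v_0\}}$ can be approximated
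by an element of $\Lambda$.

\begin{definition}
The \emph{test fields} are the following extensions of $K$.
\begin{enumerate}
\item[(a)] For $v\in\Sigma$, the completions of $K_v$ at the closed points of
$C_v$ and, if $v$ is finite, at the generic points of the special fibers of
all regular proper models of $C_v$. Each such field determines a point
$\xi\in C_v^{\rm an}$, its \emph{center}, and contains $\mathcal H(\xi)$.
\item[(b)] For a closed point $x\in\cC$, the fraction field $K_x$ of the
henselization $O_x^h$ of the local ring at $x$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:test}
Let $\ell$ be a prime invertible in $O$, and let $k_1/k$ be a finite extension
unramified outside $\Sigma$. An $\ell$-torsion class in $H^3(Kk_1)$ is zero if
it vanishes over $\sF\otimes_kk_1$ for every test field $\sF$.
\end{lemma}

\begin{proof}
Every test field of $Kk_1$ contains one of $K$, so we may assume $k_1=k$. By
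Fact \ref{f:Kato}(1) it suffices to treat each $K_v$. For $v\in\Sigma$, use
Facts \ref{f:Kato}(2) and \ref{f:local}(1). Let $v\notin\Sigma$. The completion
of $K_v$ at a closed point contains some $K_x$, so the horizontal residues
vanish. The residue along the fiber of $\cC$ at $v$ is a Brauer class of a
global function field. It vanishes at every place $x$, hence is zero. Now
apply Fact \ref{f:Kato}(2).
\end{proof}

\section{General position}

\begin{lemma}\label{l:avoid}
Let $0\ne h\in\Lambda$, and let $\cZ\subset\mathbb A^N_{\Lambda[1/h]}$ be a
closed subset whose fibers have codimension at least $3$. Suppose that the
fiber at each closed point $x$ is defined by polynomials of degree less than
$\#\kappa(x)$. Then any $u\in\Lambda[1/h]^N$ can be made to avoid $\cZ$ by
adding an element of $\Lambda^N$ that is arbitrarily small at all
$v\in\Sigma\smallsetminus\{v_0\}$.
\end{lemma}

\begin{proof}
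Let $t_1,\dots,t_N$ be the coordinates. We have $\dim\cZ\le N-1$. We modify
$u_1,\dots,u_N$ in turn so that
$\cZ_j=\cZ\cap\{t_1=u_1,\dots,t_j=u_j\}$ has dimension at most $N-1-j$. Then
$\cZ_N$ is empty. At step $j$ we need that $\{t_j=u_j\}$ contain no component
of $\cZ_{j-1}$ of dimension $N-j$.

A component lying over a single closed point $x$ is a hypersurface in
$\mathbb A^{N-j+1}_{\kappa(x)}$. By the bound on degrees, fewer than
$\#\kappa(x)$ of these components have the form $t_j=\mathrm{const}$. So some
value of $u_j(x)$ avoids them all. On each of the other components choose a
closed point, in such a way that the images of these points in
$\Spec\Lambda[1/h]$ are distinct from each other and from the previous points
$x$. Each of them excludes at most one value of $u_j$.

It thus suffices to prescribe $u_j$ at finitely many closed points, which we
achieve by adding some $\lambda\in\Lambda$. We may multiply $\lambda$ by an
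element of $O$ that equals $1$ at these points and is small at
$\Sigma\smallsetminus\{v_0\}$.
\end{proof}

\chapter{Reduced norms}\label{c:norms}

Let $k'$ be a quadratic \'etale $k$-algebra, and let $A$ be an Azumaya
$k'$-algebra of degree $n$ with a unitary $k'/k$-involution $\tau$. We allow
$k'=k\times k$ and $A=D\times D^{\rm op}$, and call this the \emph{linear
case}. Let $J\subset A$ be the space of $\tau$-symmetric elements.

A field $\sF\supset k$ \emph{splits} $A$ if $A\otimes_k\sF$ is a matrix algebra
over $k'\otimes_k\sF$. A point splits $A$ if its residue field does. Let
$\Sigma_A$ be the finite set of places $v$ such that $k_v$ does not split $A$.
Since $\Cor[A]=0$, every $v\in\Sigma_A$ splits in $k'$. For such $v$ we write
$A\otimes k_v=D_v\times D_v^{\rm op}$, so that $J\otimes k_v=D_v$.

Let $\cN(\sF)\subset\sF^\times$ be the set of reduced norms of invertible
hermitian matrices, of any size, over $A\otimes\sF$. It is a group containing
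$\sF^{\times n}$. It equals $\sF^\times$ if $\sF$ splits $A$, and in the linear
case it is the group of reduced norms of $D\otimes\sF$. For a finite extension
$\sF_1/\sF$ we have $N_{\sF_1/\sF}\,\cN(\sF_1)\subset\cN(\sF)$, as one sees by
comparing the transfer of a hermitian matrix with that of the identity matrix.

\section{The norm theorem}

\begin{theorem}\label{t:norm}
If $c\in K^\times$ lies in $\cN(K_v)$ for all $v\in\Sigma_A$, then $c\in\cN(K)$.
\end{theorem}

In the linear case this proves Theorem \ref{t:main} for $\SL_1(D)$, because
$H^1(K,\SL_1(D))=K^\times/\cN(K)$.

Call an affine open $C^\circ$ \emph{adapted} if all points of
$C\smallsetminus C^\circ$ split $A$. For such $C^\circ$ we take for $\Phi$ a
product of distinct minimal polynomials of generators of the residue fields of
these points. Then every field containing a root of $\Phi$ splits $A$.

\begin{lemma}\label{l:near1}
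Let $C^\circ$ be adapted. There are a monic $\Psi\in k[t]$ of degree $n$ with
$\Psi(0)=(-1)^n$ and a number $\varepsilon>0$ with the following property. Let
$v\in\Sigma_A$, let $0\neq\varphi\in\Lambda_v$ satisfy
$\|\varphi-1\|_v<\varepsilon$, and let $\theta$ be a root of
$\Psi(t)+(-1)^n(\varphi-1)$. Then $K_v(\theta)$ splits $A$. In particular,
$\varphi\in\cN(K_v)$.
\end{lemma}

\begin{proof}
For finite $v\in\Sigma_A$, take the minimal polynomial of a generator of norm
$1$ of the unramified extension of degree $n$. For real $v\in\Sigma_A$, take a
product of $n/2$ distinct polynomials $t^2-at+1$ with $|a|<2$. Let $\Psi$
approximate all of these. Then each of its roots generates a splitting field of
$D_v$. Choose $\varepsilon$ smaller than the constants in \eqref{e:Hensel} for
$\Psi$.

Let $y'$ be a closed point of the smooth projective curve with function field
$K_v(\theta)$, and let $y$ be its image in $C_v$. If $y\notin\Omega_v$, then $y$
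splits $D_v$. If $y\in\Omega_v$, then $|\Psi(\theta(y'))|<\varepsilon$, so
$\kappa(y')$ contains a root of $\Psi$. In both cases $y'$ splits $D_v$, and Fact
\ref{f:local}(2) applies. Finally, $\varphi$ is a product of norms of such
elements $\theta$.
\end{proof}

\begin{lemma}\label{l:divisor}
\leavevmode
\begin{enumerate}
\item[\rm(1)] If $c$ is as in Theorem \ref{t:norm}, then $\ord_x(c)$ is divisible
by the index of $A\otimes\kappa(x)$ for every closed point $x\in C$.
\item[\rm(2)] Let $m_x$ be integers, almost all zero, with this divisibility
property. Then there is $\nu\in\cN(K)$ with $\ord_x(\nu)=m_x$ at every point $x$
that does not split $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Taking residues in $(c)\cup[D_v]=0$, we see that $\ord_x(c)[A]$ is locally
trivial over $\kappa(x)$. Hence it is trivial, and over a number field the period
equals the index.

(2) We may assume that only one $m_x$ is nonzero, and that it equals the index.
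Choose an idempotent $e\in J\otimes\kappa(x)$ of rank $m_x$, a uniformizer $\pi$ at
$x$, and an adapted $C^\circ\ni x$. Let $s\in J\otimes k[C^\circ]$ be a general
element congruent to $1+(\pi-1)e$ modulo a high power of $\pi$. The elements of
corank at least $2$ have codimension $4$ in $J$. So $s$ has corank at most $1$ at
all other points of $C^\circ$. A point where the corank is $1$ splits $A$. Take
$\nu=\Nrd s$.
\end{proof}

\section{Locally split algebras}

\begin{proposition}\label{p:symbol}
Suppose that every $K_v$ splits $A$. Let $\ell$ be a prime with
$\mu_\ell\subset k$, and let $Q=(a,b)$ be a symbol algebra of degree $\ell$ over
$K$. Then $K^\times=\cN(K)\cdot\Nrd Q^\times$.
\end{proposition}

\begin{proof}
By Tsen's theorem, $Q$ splits over $KE$ for some finite extension $E/k$. Let
$\Phi$ be the minimal polynomial of a generator of $E$, and choose $C^\circ$ as in
\S\ref{ss:test}. Let $Z$ be the set of zeros and poles of $a$ and $b$ in $C^\circ$.

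Every closed point of $C$ splits $A$, since it does so locally. By weak
approximation, $\cN(K)$ therefore contains functions with any prescribed orders
at the points of $Z$. So it suffices to treat a nonzero $\varphi\in k[C^\circ]$
with no zero in $Z$. Choose $\Sigma$ so large that:
\begin{itemize}
\item $\ell\in O^\times$, $\varphi\in\Lambda$, and $(k',A,\tau)$ has good reduction
over $O$;
\item the closure $\overline Z$ of $Z$ in $\cC^\circ$ is finite \'etale over $O$;
\item $\varphi$ is invertible on $\overline Z$, and $a,b$ are invertible on
$\cC^\circ\smallsetminus\overline Z$.
\end{itemize}
We write $J$ also for its model over $O$, and put
$\Sigma'=\Sigma\smallsetminus\{v_0\}$.

For $v\in\Sigma'$ choose an idempotent $e_v\in J\otimes\Lambda_v$ of rank $1$. If
$v\notin\Sigma_A$, it can be taken constant. If $v\in\Sigma_A$, it exists because
$D_v\otimes\Lambda_v$ is the endomorphism algebra of a projective module over a
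Dedekind ring. Put $s_v=1+(\varphi-1)e_v$, so that $\Nrd s_v=\varphi$.

\emph{Step 1.} Let $R=k[C^\circ]/(\varphi)\times\prod_{z\in Z}\kappa(z)$. We find
$\bar s\in J\otimes R$ which lifts to $J\otimes\Lambda$, satisfies
$\Nrd\bar s=\varphi$, and is as close as we wish to the image of $s_v$ for all
$v\in\Sigma'$.

The algebra $A\otimes R$ is split. So the idempotents of rank $1$ in $J\otimes R$
form an open subset of a Weil restriction of $\mathbb P^{n-1}$, which is a smooth
rational $k$-variety. Choose such an idempotent $e$ close to all the $e_v$, and
start from $1+(\varphi-1)e$. It remains to make each component integral.

Multiply the first component by a sufficiently divisible element of $O$ that is
close to $1$ at $\Sigma'$. Its reduced norm stays $0$. Over a nonarchimedean
local field, two invertible hermitian matrices with the same determinant are
equivalent under $\SL_n$. Hence the component at $z$ is
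$\SL_1(A\otimes\kappa(z))$-equivalent to an integral element at each place outside
$\Sigma$. By strong approximation for $\SL_n$, a single global element close to
$1$ at $\Sigma'$ makes it integral. This gives $\bar s$.

\emph{Step 2.} Fix in advance a subspace $V\subset J\otimes k[C^\circ]$ that maps
isomorphically onto $J\otimes R$. Let $s'_v\in s_v+V\otimes k_v$ have image
$\bar s$. Then $\Nrd s'_v-\varphi$ is a small element of a fixed
finite-dimensional space, and it is divisible by $\varphi$. Hence
$\Nrd(s'_v)/\varphi$ is close to $1$.

Let $I=\ker[\Lambda\to R]$. By strong approximation in $J\otimes I$, there is a
lift $s\in J\otimes\Lambda$ of $\bar s$ that approximates $s'_v$ for all
$v\in\Sigma'$. Then $\psi=\Nrd(s)/\varphi$ is a nonzero element of $k[C^\circ]$.
It is a unit at every point of $\overline Z$, and $\|\psi-1\|_v$ is small for all
$v\in\Sigma$.

\emph{Step 3.} We check that $(\psi)\cup[Q]$ vanishes over every test field
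$\sF$. This is clear if $\sF$ contains a root of $\Phi$, so assume it does not. In
type (a), the center then lies in $\Omega_v$, and $\psi$ is an $\ell$-th power in
$\sF$. In type (b), we have $x\in\cC^\circ$, and the cup product of two units of
$O_x^h$ is zero because $\kappa(x)$ is finite. So $Q$ splits over $K_x$ if
$x\notin\overline Z$. If $x\in\overline Z$, then $\psi$ is a unit, and $a,b$ are
units times powers of a local equation of $\overline Z$. So $(\psi,a,b)$ is a sum
of symbols with two unit entries, and is again zero.

By Lemma \ref{l:test} and Fact \ref{f:Rost}(3), we get $\psi\in\Nrd Q^\times$.
Since $\varphi=\Nrd(s)/\psi$, this proves the proposition.
\end{proof}

\begin{corollary}\label{c:locsplit}
If every $K_v$ splits $A$, then $\cN(K)=K^\times$.
\end{corollary}

\begin{proof}
The hypothesis passes to finite extensions of $K$, each viewed as a function field
over its own field of constants. Fix a prime $\ell$. To treat the $\ell$-primary
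part of the torsion group $K^\times/\cN(K)$, we may extend $k$ by a degree prime
to $\ell$. So we may assume that $\mu_\ell\subset k$, that $A$ has $\ell$-power
period, and that we are in the linear case if $\ell$ is odd.

Let $\ell^m$ be the period of $A\otimes K$. If $m=0$, we are done. Otherwise there
is $\beta\in H^2(K,\mu_\ell)$ all of whose splitting fields kill $\ell^{m-1}[A]$.
In the linear case take $\beta=\ell^{m-1}[D]$. In the other case $2^{m-1}[A]$ has
order $2$ and corestriction zero, so it is the restriction of such a $\beta$.

By \cite{MS}, $\beta$ is a sum of $j$ symbols for some $j$. By Proposition
\ref{p:symbol}, the group $K^\times/\cN(K)$ is generated by norms from finite
extensions that split the first symbol. Over such an extension either $m$ or $j$
decreases. We conclude by induction on $(m,j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:norm}]
By Lemma \ref{l:divisor} we may assume that $c$ is a unit on an adapted $C^\circ$.
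For $v\in\Sigma_A$, the equation $\Nrd y=c^{-1}$ in $M_2(D_v)$ defines a
generically trivial $\SL_2(D_v)$-torsor over $C_v^\circ$. By Lemma
\ref{l:curves}(2) it has a solution $y_v$ over $\Lambda_v$. Approximate the $y_v$
by a hermitian $2\times2$ matrix $s$ over $A\otimes k[C^\circ]$, and replace $c$ by
$c\Nrd s$. Then $\|c-1\|_v<\varepsilon$ for all $v\in\Sigma_A$.

Now $c$ is a product of norms from the fields $K(\theta)$, where $\theta$ is a root
of $\Psi(t)+(-1)^n(c-1)$. By Lemma \ref{l:near1}, these fields satisfy the
hypothesis of Corollary \ref{c:locsplit}. Hence $c\in\cN(K)$.
\end{proof}

\chapter{Special unitary groups}\label{c:unitary}

We keep the notation of Chapter \ref{c:norms}, with $k'=k(\sqrt{d'})$ a field. A bar
denotes the conjugation of $k'/k$. For $v\in\Sigma_A$ and $z\in Kk'$, we write $z_v$
for the first component of $z$ in $K_v\times K_v$.

\section{Preliminary reductions}

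\begin{theorem}\label{t:unitary}
A locally trivial torsor under $\SU(A,\tau)$ over $K$ is trivial.
\end{theorem}

Let $s_0$ be an invertible hermitian matrix over $A$. Torsors under $\SU(s_0)$
correspond to pairs $(s,z)$ with $s$ hermitian and $\Nrd s=z\bar z\,\Nrd s_0$, up to
change of basis \cite[\S29]{KMRT}. The pair $(s_0,z)$ is trivial if and only if
$z=\nu/\bar\nu$ for a reduced norm $\nu$ of $A$ \cite[Proposition 6.1]{Me}.

This criterion and Witt cancellation show that adding a fixed form to both $s$ and
$s_0$ does not affect triviality. We may also replace $A$ by $M_2(A)$. So we assume
that $n$ is even and that $G=\SU(s_0)$, where $s_0$ is the standard hyperbolic
matrix of size $2r$ with $r$ even. Then $\Nrd s_0=1$. At $v\in\Sigma_A$, a pair
$(s,z)$ is trivial if and only if $z_v\in\cN(K_v)$.

\begin{lemma}\label{l:z}
A locally trivial pair $(s_0,z)$ is trivial.
\end{lemma}

\begin{proof}
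We may assume $\Sigma_A\neq\emptyset$. Apply Lemma \ref{l:divisor} over $k'$, in the
linear case, to the central simple algebra $A$. Since $z\bar z=1$, the divisor of $z$
is supported on pairs of conjugate points, with opposite multiplicities. After
multiplying $z$ by some $\nu/\bar\nu$, we may therefore assume that $z$ is a unit on
an adapted $C^\circ$.

Choose $\mu\in k'[C^\circ]$ approximating $(1,0)$ at every $v\in\Sigma_A$, and put
$\lambda=\mu+z\bar\mu$. Then $z=\lambda/\bar\lambda$, and $\lambda$ is close to
$(1,z_v^{-1})$. By Lemma \ref{l:near1}, both components of $\lambda$ lie in
$\cN(K_v)$. By Theorem \ref{t:norm} over $k'$, the element $\lambda$ is a reduced norm.
\end{proof}

So it remains to show that the hermitian form $h$ underlying a locally trivial torsor
$X$ is hyperbolic. By \cite{BL} we may pass to an extension of $k$ of odd degree. We
thus assume that the index of $A$ is a power of $2$, and argue by induction on it,
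for all $k$ and $C$ at once. If $A$ is split, the trace form of $h$ is hyperbolic by
Facts \ref{f:Kato}(1) and \ref{f:local}(3), and hence so is $h$.

\section{The induction step}

Suppose $\Sigma_A\ne\emptyset$. Choose a quadratic extension $F/k$ that is nonsplit at
all $v\in\Sigma_A$ and at all real places that are nonsplit in $k'$. Then $F\ne k'$.
Let $L=k(\sqrt d)$ be the third quadratic subfield of $\tilde k=k'F$. Both
$A\otimes_kF$ and $A\otimes_kL$ have smaller index than $A$. Every archimedean place
of $F$ splits in $\tilde k$. Let $\sigma$ generate $\mathrm{Gal}(\tilde k/k')$, and let
$\Tr$ denote the transfer of hermitian forms along $\Tr_{F/k}$.

\subsection*{Step 1: $h$ is a transfer}
Extend $X$ to an adapted $C^\circ$. By induction and Lemma \ref{l:curves}, it becomes
trivial over $C^\circ_L$. So it is given by a descent datum
$y\mapsto\tilde y=g\,\sigma(y)$ on the standard module $(A\otimes L[C^\circ])^{2r}$,
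where $g\in G(L[C^\circ])$.

Let $W\subset(A\otimes L)^{2r}$ be a general constant Lagrangian, and let $b$ be a basis
of $W$. Geometrically, $W$ and $\sigma W$ are two independent general points of the
Grassmannian of $rn$-planes in $2rn$-space. The pairs of planes meeting in dimension at
least $2$ form a subset of codimension $4$. Hence $W\cap\tilde W$ is zero at the generic
point of $C^\circ$, and has reduced dimension at most $1$ at every closed point $y$.
Where it is nonzero, it descends to a module of reduced dimension $1$ over
$A\otimes\kappa(y)$, so $y$ splits $A$. Remove these points. Then $C^\circ$ is still
adapted, and $(b,\tilde b)$ is a basis over $C^\circ_L$.

The matrix $\big(h(\tilde b_i,b_j)\big)$ is hermitian for $\tau\sigma$. It therefore
defines a hermitian form $h'$ over $A\otimes_kKF$, and $y\mapsto y+\tilde y$ is an
isometry $\Tr h'\cong h$. Put
\[
\delta=\Nrd\big(h(\tilde b_i,b_j)\big)\in F[C^\circ]^\times,\qquad
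z=\Nrd(b,\tilde b)\in k'[C^\circ]^\times .
\]
Here $z$ is fixed by $\sigma$ because $\Nrd g=1$ and $n$ is even. Computing the Gram
matrix of $(b,\tilde b)$ gives
\begin{equation}\label{e:norms}
N_{F/k}(\delta)=N_{k'/k}(z).
\end{equation}
The basis $\big(b+\tilde b,\sqrt d\,(b-\tilde b)\big)$ is defined over $K$, and its reduced
norm is $z(4d)^{rn/2}$. Since $X$ is locally trivial and $r$ is even, we get
$z_v\in\cN(K_v)$ for all $v\in\Sigma_A$.

\subsection*{Step 2: correcting the discriminant}
Choose $c_1\in k[C^\circ]$ approximating $z_v^{-1}$, and $\mu\in\tilde k[C^\circ]$
approximating $(1,z_v/\delta)$, at every $v\in\Sigma_A$. The elements
\[
\delta_1=\delta c_1N_{\tilde k/F}(\mu),\qquad z_1=zc_1N_{\tilde k/k'}(\mu)
\]
again satisfy \eqref{e:norms}, and both are close to $1$. So are
\[
u_1=\tfrac12(\delta_1+z_1),\qquad
c_2=\tfrac14\big(\Tr_{F/k}\delta_1+\Tr_{k'/k}z_1\big).
\]
By \eqref{e:norms} we have $N_{\tilde k/F}(u_1)=\delta_1c_2$. With $c=c_1c_2$ and
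$u=u_1/\mu$, this reads
\[
\delta c=N_{\tilde k/F}(u).
\]
By Lemma \ref{l:near1}, applied over $k$ and over $F$, we have $c\in\cN(K_v)$ for
$v\in\Sigma_A$, and both components of $u$ are local reduced norms of $A\otimes F$.

By Theorem \ref{t:norm}, $c=\Nrd s_1$ for a hermitian matrix $s_1$ over $A\otimes K$. We may
assume that its size $r_1$ is even. Take $e\in F^\times$ of trace zero, and put
\[
h''=h'\perp es_1,\qquad X''=\big(h'',\,ue^{r_1n/2}\big).
\]
The form $\Tr(es_1)$ is hyperbolic, so $\Tr h''$ is Witt equivalent to $h$. The pair $X''$ is
a torsor over $KF$ under the special unitary group of a hyperbolic form. It is trivial at
every place of $F$ that splits in $\tilde k$.

\subsection*{Step 3: correcting the Rost invariant}
Let $\rho\in H^3(KF)$ be the Rost invariant of $X''$. Let $w$ be a place of $F$ that does not
split in $\tilde k$. Then $w$ is finite and $F_w$ splits $A$. By Fact \ref{f:Rost}(4),
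$\rho_w$ is the Arason invariant of the trace form of $h''_w$, and $X''_w$ is trivial exactly
when $\rho_w=0$.

Let $S$ be the finite set of places of $k$ lying below a place $w$ with $\rho_w\ne0$. These
places do not split in $k'$, so $S\cap\Sigma_A=\emptyset$. Since $\Tr h''$ is locally
hyperbolic,
\begin{equation}\label{e:cor}
\textstyle\sum_{w|v}\Cor\rho_w=0\qquad\text{for all }v\in S.
\end{equation}

By weak approximation, choose a finite extension $E/k$ that splits $A$, is totally split at
$S$, and is linearly disjoint from $\tilde k$ and from the residue fields of the points
$x\in C_F$ at which $\rho$ ramifies. For each $v\in S$ pick one place $\hat v$ of $E$ over $v$.
The places of $EF$ over $\hat v$ correspond to the places $w|v$ of $F$, and have the same
completions.

Put $\rho_w$ at these places of $EF$, and $0$ at all others. Above each ramification point $x$
there is a single point of $C_{EF}$. At that point, the residues of our family have the same
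nonzero local invariants as the residue of $\rho$ at $x$. These invariants sum to zero. By Fact
\ref{f:Kato}(1), the family comes from a class $\rho_E\in H^3(KEF)$.

The class $\rho_E$ is killed by $k'$ locally, hence globally. By \cite{MS} we may write
$\rho_E=\sum_i(d',a_i,b_i)$. Consider the hermitian form
$q=\;\perp_i\langle1,-a_i\rangle\otimes\langle1,-b_i\rangle$ for the extension $KEFk'/KEF$.

The trace form of $\Tr_{EF/E}\,q$ lies in $I^3(KE)$. Its Arason invariant is $\Cor\rho_E$, which
is zero by \eqref{e:cor} and Fact \ref{f:Kato}(1). Its signature vanishes at orderings with
$d'>0$, because it is a multiple of $\langle1,-d'\rangle$. It vanishes at orderings with $d'<0$,
because they do not extend to $F$. By Fact \ref{f:local}(3), the form $\Tr_{EF/E}\,q$ is
hyperbolic.

Add hyperbolic planes to $q$ and use a Morita equivalence defined over $E$. Then $q$ becomes a
torsor under the special unitary group of a hyperbolic form over $A\otimes KEF$. Let
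$X'''=(h''',z''')$ be its transfer to $KF$. It has three properties:
\begin{itemize}
\item it is trivial at the places that split in $\tilde k$, since there it comes from a torsor
under a split special linear group;
\item at every other place $w$ its Arason invariant is $\rho_w$;
\item $\Tr h'''=\Tr_{E/k}\Tr_{EF/E}\,q$ is hyperbolic.
\end{itemize}
As $2\rho_w=0$, the sum $X''\perp X'''$ is locally trivial. By induction it is trivial, so
$h''\perp h'''$ is hyperbolic. Applying $\Tr$, we find that $h$ is hyperbolic. This proves
Theorem \ref{t:unitary}.\qed

\chapter{Exceptional groups}\label{c:exc}

In this chapter $G$ is an absolutely simple simply connected $k$-group, not of type $A$, and $X$
is a locally trivial $G$-torsor over $K$. The group $G$ is isotropic at every finite place
\cite[Chapter 6]{PR}, and $r_G(X)=0$ by Fact \ref{f:Kato}(1).

\section{Parabolic reductions in general position}

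Let $L/k$ be cyclic of prime degree, and let $P\subset G_L$ be a proper parabolic subgroup. Put
$Y=R_{L/k}(G_L/P)$, with base point $y_0$. Assume that the $G$-orbit of $y_0$ is open, and let $M$
be the stabilizer of $y_0$. A $K$-point of $X\times^GY$ in the open orbit defines a class
$\eta\in H^1(K,M)$ that maps to $X$.

We use \S\ref{ss:test}, with $\Phi$ the minimal polynomial of a generator of $L$. We take $\Sigma$
so large that $6\in O^\times$ and that all the $k$-groups and varieties under consideration have
good reduction over $O$.

\begin{proposition}\label{p:section}
Suppose that $X$ is trivial over $KL$. Let $Z\subset Y$ be a closed $G$-stable subset of
codimension at least $3$. For $\Sigma$ large enough, $X$ extends to a torsor $\cX$ over
$\cC^\circ$, and $\cX\times^GY$ has a rational section $s$, generically in the open orbit, such
that:
\begin{enumerate}
\item[\rm(a)] the class $\eta$ defined by $s$ is trivial over every test field of type {\rm(a)} that
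does not contain $L$;
\item[\rm(b)] if $x\in\cC$ is a closed point with $L\not\subset K_x$, then $s$ is defined at $x$ and
$s(x)\notin\cX\times^GZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{l:curves}, the torsor $X$ extends to $C^\circ$ and becomes trivial over $C^\circ_L$. For
$\Sigma$ large, the extension and its trivialization spread out over $O$. The trivialization
identifies $\cX\times^GY$ with $Y\times\cC^\circ$. The fibers of $\cX\times^GZ$ become translates of
$Z$ under $R_{L/k}G_L$. We put in $\Sigma$ a place inert in $L$ at which $C$ has a rational point,
so that some $\Omega_v$ is nonempty.

\emph{Local sections.} Let $v\in\Sigma$ with $\Omega_v\ne\emptyset$. Then $\cX$ is trivial over $B_v$.
If $G_{k_v}$ is isotropic, this follows from Lemma \ref{l:curves}(2). Otherwise $v$ is real and
$G(\R((\pi)))=G(\R[[\pi]])$, so a generic trivialization has no pole at a real point. Fix a
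trivialization over $B_v$. Let $s_v\colon C_v\to Y$ be the section that corresponds to the constant
section $y_0$.

\emph{Choice of a chart.} Let $U$ be the unipotent radical of $P$. Consider the translates
$W_\gamma$ of a fixed big cell of $G_L/P$ by the Zariski dense set of $\Sigma$-integral points
$\gamma\in U(L)$. Geometrically, $Y$ is a product of $[L:k]$ flag varieties. For a given geometric
point $y$ of $C_v$, consider the condition that no component of $s_v(y)$ lie in the corresponding
conjugate of $W_\gamma$. This condition on $\gamma\in R_{L/k}U$ has codimension at least
$[L:k]\ge2$. So we may choose $\gamma$ such that it holds for no $y$ and no $v$.

At a closed point $y\in\Omega_v$, the components of $s_v(y)$ are conjugate over $\kappa(y)$. Hence
$s_v(y)$ lies in $R_{L/k}W_\gamma\cong\mathbb A^N$. Thus $s_v$ is given by some $u_v\in B_v^N$.

\emph{Approximation.} Write $u_v$ with numerators in $\Lambda_v$ and a denominator
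$\prod_i\Phi(a_{v,i})$, using the same number of factors for all $v$. Approximate the numerators and
the $a_{v,i}$ by elements of $\Lambda$. By \eqref{e:Hensel}, we obtain $h=\prod_i\Phi(a_i)$ and
$u\in\Lambda[1/h]^N$ with $\|u-u_v\|_v$ as small as we wish. The scheme $\Spec\Lambda[1/h]$ contains
every closed point $x\in\cC$ with $L\not\subset K_x$.

Embed $Y$ in a projective space equivariantly for $R_{L/k}G_L$. This shows that, in our chart, all
translates of $Z$ are defined by polynomials whose degree is bounded independently of $\Sigma$ and
$\gamma$. For $\Sigma$ large, Lemma \ref{l:avoid} therefore applies. After a small change of $u$, the
section $s$ with coordinates $u$ satisfies (b).

The global and the local trivializations differ by an element of $(R_{L/k}G_L)(B_v)$. This element,
its inverse, and $u_v$ are bounded on $\Omega_v$. So in the local trivialization, $s(\xi)$ is
uniformly close to $y_0$ for $\xi\in\Omega_v$. The orbit map $G\to Y$ is smooth, so it has an analytic
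section near $y_0$. Hence $s(\xi)\in G(\mathcal H(\xi))\,y_0$. In particular, $s$ is generically in the
open orbit. Assertion (a) follows, using Hensel's lemma when $\xi$ is a closed point.
\end{proof}

\section{Quadratic descent}\label{ss:quadratic}

Now let $[L:k]=2$, and suppose that $P$ is opposite to its conjugate. Then $M_L$ is their common Levi
subgroup. Let $\Theta$ be the set of nodes of the Dynkin diagram that do not belong to $M$.

The fundamental weights $\varpi_i$ with $i\in\Theta$ form a basis of the character group of $M$. An
element of the Galois group sends $\varpi_i$ to $\pm\varpi_{\epsilon(i)}$, where $\epsilon$ is a diagram
automorphism and the sign is given by the character of $L/k$. So over a field $\sF\supset k$, the torus
$M/M^{\rm der}$ is a product indexed by the Galois orbits in $\Theta$. Its $H^1$ vanishes if
$L\subset\sF$.

For $\eta\in H^1(K,M)$ and $\sF\supset K$, let $\Theta_\sF(\eta)$ be the union of the orbits at which the
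image of $\eta$ in $H^1(\sF,M/M^{\rm der})$ has a nontrivial component.

\begin{definition}
The class $\eta$ is \emph{sparse} if $\Theta_\sF(\eta)$ is empty for every test field $\sF$ of type (a),
and contains no two adjacent nodes for every test field of type (b).
\end{definition}

\begin{lemma}\label{l:sparse}
If $X$ is trivial over $KL$, then $X$ comes from a sparse class.
\end{lemma}

\begin{proof}
The geometric $G$-orbits in $Y$ are those of the pairs $(wP,P^-)$, where $w$ is of minimal length in its
double coset for the Weyl group of $M$. The codimension of the orbit is the length of $w$. Let $Z$ be
the union of the orbits of codimension at least $3$, and take $s$ and $\eta$ from Proposition
\ref{p:section}. Only the test fields $K_x$ that do not contain $L$ remain to be considered.

The point $s(x)$ lies in an orbit for which $w$ has length at most $2$. The Frobenius of $\kappa(x)$
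interchanges the two factors of $Y$, so it acts on orbits by $w\mapsto\epsilon(w)^{-1}$. Since $s(x)$ is
rational, $w=\epsilon(w)^{-1}$. If $w=s_is_j$ with $i$ and $j$ adjacent, then $\epsilon$ would interchange
$i$ and $j$. This is impossible outside type $A$. Hence the support $I$ of $w$ is $\epsilon$-stable and
contains no two adjacent nodes.

Enlarge $P$ to the parabolic subgroup $P_I$ obtained by adding the nodes of $I$. Define $Y_I$ and $M_I$
accordingly. All of these are defined over $O_x^h$, or over $O_x^h\otimes L$ in the case of $P_I$. The
image of $s(x)$ in $Y_I$ lies in the open orbit. So the image of $\eta$ in $H^1(K_x,M_I)$ comes from
$H^1(O_x^h,M_I)$, which is trivial by Lang's theorem and Hensel's lemma. The weights $\varpi_j$ with
$j\in\Theta\smallsetminus I$ extend to characters of $M_I$. Therefore $\Theta_{K_x}(\eta)\subset I$.
\end{proof}

Let $o\subset\Theta$ be a Galois orbit over $k$, none of whose nodes is adjacent to a node of $M$. Since
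$G$ is not of type $A$, no two nodes of $o$ are adjacent. The coroots $\alpha_i^\vee$ with $i\in o$
generate a central torus $T_o\subset M$, and
\[
M=T_o\times M',\qquad M'=\textstyle\bigcap_{i\in o}\ker\varpi_i .
\]

\begin{lemma}\label{l:move}
Let $\eta=(f,\eta')\in H^1(K,T_o)\times H^1(K,M')$ be sparse. Then $(1,\eta')$ is sparse, and it has the
same image in $H^1(K,G)$ as $\eta$.
\end{lemma}

\begin{proof}
The first assertion is clear. The roots $\pm\alpha_i$ with $i\in o$ generate a subgroup
$G_o=R_{k_o/k}\SL_1(Q)$, where $Q$ is a quaternion algebra over a finite extension $k_o/k$. This subgroup
contains $T_o$ and is normalized by $M'$. Its twist by $\eta'$ is $G_o'=R_{Kk_o/K}\SL_1(Q')$ for some
quaternion algebra $Q'$. It suffices to show that $f$ is trivial in $H^1(K,G_o')$. By Fact
\ref{f:Rost}(3) and Lemma \ref{l:test}, we may check this over each test field $\sF$.

Over $\sF$, the group $G'_o$ is a product indexed by the Galois orbits $o_1\subset o$. Suppose that $f$ has
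a nontrivial component at $o_1$. Then $\sF$ is of type (b), and no neighbor of $o_1$ lies in
$\Theta_\sF(\eta)$.

The group $M'$ acts on the factor at $o_1$ through the characters $\alpha_i|_{M'}$ with $i\in o_1$. These
are combinations of the weights $\varpi_j$ with $j$ adjacent to $o_1$. So twisting by $\eta'$ does not
change this factor. It is thus a Weil restriction of the split group $\SL_2$, because $Q$ has good
reduction. Hence its $H^1$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:descent}]
Take for $P$ a Borel subgroup of $G_L$ that is opposite to its conjugate. Then $M$ is the product of the
tori $T_o$ over all Galois orbits $o$. By Lemma \ref{l:sparse}, the torsor $X$ comes from a sparse class.
By Lemma \ref{l:move}, we may replace its components by $1$ one after another.
\end{proof}

\section{Groups of type $E_6$}

\begin{proposition}\label{p:E6inner}
If $k$ is totally imaginary and $G$ is of inner type $E_6$, then $X$ is trivial.
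\end{proposition}

\begin{proof}
The group $G$ is determined by its Tits algebra, which has index $1$ or $3$. If $G$ is split, apply Fact
\ref{f:Rost}(3). The split group contains $\SL_3\times G_2$, and its center is the center of $\SL_3$. So in
the remaining case $G$ is obtained by twisting with a $\mathrm{PGL}_3$-cocycle. It contains
$\SL_1(D)\times G_2$, where $D$ is a division algebra of degree $3$ and $G_2$ is split.

Choose a cyclic cubic subfield $L\subset D$. Put $T=R^1_{L/k}\mathbb G_m\subset\SL_1(D)$ and $M=Z_G(T)$.
Under $\SL_3\times G_2$ we have
\[
\mathbf{78}=(\mathbf8,\mathbf1)+(\mathbf1,\mathbf{14})+(\mathbf8,\mathbf7),\qquad
\mathbf{27}=(\mathbf3,\mathbf7)+(\bar{\mathbf6},\mathbf1).
\]
Hence $M$ is geometrically a Levi subgroup of type $D_4$ with connected center $T$. The Galois group permutes
cyclically the three $8$-dimensional weight spaces of $T$ in $\mathbf{27}$. So $M^{\rm der}$ is of type
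${}^3D_4$. It contains the split $G_2$, and is therefore quasi-split.

Let $P\subset G_L$ be defined by the cocharacter $\mathrm{diag}(t^2,t^{-1},t^{-1})$ of $T_L$. It has
codimension $16$, and its three conjugates intersect in $M$. Since $78-30=3\cdot16$, the orbit of $y_0$ is
open. The group $G_L$ is split, so $X$ is trivial over $KL$. Let $\eta\in H^1(K,M)$ be given by Proposition
\ref{p:section} with $Z=\emptyset$.

The isogeny $T\to M/M^{\rm der}$ has degree a power of $2$, and $H^1$ of both tori is killed by $3$. So this
isogeny induces a bijection on $H^1$ over every field. Therefore $\eta=f\cdot\eta_1$, where $f\in H^1(K,T)$
and $\eta_1$ comes from $H^1(K,M^{\rm der})$.

The class $f$ is trivial over every test field of type (a), and $D$ splits over every test field of type (b).
By Lemma \ref{l:test} and Fact \ref{f:Rost}(3), $f$ is trivial in $H^1(K,\SL_1(D))$, and hence in $H^1(K,G)$.
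Twisting by $f$ does not change $M^{\rm der}$. By Fact \ref{f:Rost}(1) and (2),
\[
r_{M^{\rm der}}(\eta_1)=r_G(X)-r_G(f)=0 .
\]
So $\eta_1$ is trivial by Fact \ref{f:Rost}(3). Thus $X$ is the image of $f$, and is trivial.
\end{proof}

\begin{proposition}\label{p:E6quad}
Let $G$ be of type $E_6$, and let $L/k$ be a quadratic extension with $L$ totally imaginary. If $X$ is trivial
over $KL$, then $X$ is trivial.
\end{proposition}

\begin{proof}
We use Bourbaki's numbering, in which the node $2$ is adjacent only to the branch node $4$. Over a $p$-adic
field, every group of type $E_6$ has a parabolic subgroup with $\Theta=\{2,4\}$ \cite{Ti}. By Fact
\ref{f:local}(4), so does $G_L$. We choose one that is opposite to its conjugate.

By Lemma \ref{l:sparse}, the torsor $X$ comes from a sparse class $\eta$, which by construction satisfies
Proposition \ref{p:section}(a). By Lemma \ref{l:move} with $o=\{2\}$, the torsor $X$ also comes from the
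projection $\eta'$ of $\eta$ to $M'=\ker\varpi_2$. Let $H$ be the derived group of the twisted Levi subgroup
obtained from $M$ by adding the node $4$. It is a simply connected $k$-group of type $A_5$, and it contains
$M'$. Let $X'\in H^1(K,H)$ be the image of $\eta'$.

We claim that $X'$ is locally trivial. By Fact \ref{f:Rost}(2) we have $r_H(X')=r_G(X)=0$. At a finite place,
$H$ is either $\SL_1$ of an algebra of degree $6$, or the special unitary group of a hermitian form over a
field. So $X'$ is trivial there by Fact \ref{f:Rost}(3) and (4). At a real place, $\eta$ is trivial over the
completion at every real point, because $L$ is totally imaginary. The same then holds for $\eta'$ and $X'$. So
Fact \ref{f:local}(1) applies at all archimedean places. This proves the claim.

By Theorems \ref{t:norm} and \ref{t:unitary}, the torsor $X'$ is trivial. Hence so is $X$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{ss:end}

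By Shapiro's lemma we may assume that $G$ is absolutely simple. Let $X$ be a locally trivial torsor. Type $A$ is
covered by Theorems \ref{t:norm} and \ref{t:unitary}. Types $B_n$, $C_n$, and non-trialitarian $D_n$ are covered by
the theorem of Parimala and Preeti \cite{PP}.

Let $G$ be of type $G_2$, $F_4$, $E_7$, or ${}^{3,6}D_4$. Choose a totally imaginary quadratic extension $L/k$ that is
nonsplit at each finite place $v$ where $G$ is not quasi-split. In type $D_4$, require also that $L_v$ differ from the
quadratic factor, if there is one, of the cubic \'etale algebra attached to $G_{k_v}$. Then $L$ kills all the local Tits
classes. So $G_L$ is locally quasi-split, and hence quasi-split by Fact \ref{f:local}(4). By Facts \ref{f:Kato}(1) and
\ref{f:Rost}(3), the torsor $X$ is trivial over $KL$. By Theorem \ref{t:descent}, it is trivial.

Finally, let $G$ be of type $E_6$. Choose a totally imaginary quadratic extension $L/k$, and let $L_1/L$ be an extension
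of degree at most $2$ over which $G$ is of inner type. By Proposition \ref{p:E6inner}, the torsor $X$ is trivial over
$KL_1$. Applying Proposition \ref{p:E6quad} at most twice, we conclude that $X$ is trivial.\qed

\backmatter
\end{document}
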